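\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\N}{\mathbb N}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\numberwithin{equation}{section}

\begin{document}

\title[Subspaces without the invariant subspace property]{Every Banach space has a subspace of Gowers--Maurey type or a subspace without the invariant subspace property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract}
We prove that every infinite dimensional Banach space has a subspace which is hereditarily indecomposable, or is tight by support, or admits a quasinilpotent operator without non-trivial closed invariant subspaces.

\section{Introduction}

In 2001 G.~Androulakis and Th.~Schlumprecht \cite{AS} examined a candidate for a positive solution of the invariant subspace problem. It was the hereditarily indecomposable (HI) space $GM$ of W.T.~Gowers and B.~Maurey \cite{GM}, on which every operator is a scalar plus a strictly singular operator. If the strictly singular part were always compact, the theorem of Aronszajn and Smith \cite{ArS} would provide invariant subspaces. It was shown in \cite{AS} that it need not be compact. Positive solutions were found later by S.A.~Argyros and R.G.~Haydon \cite{AH}, and by Argyros and P.~Motakis \cite{AM}, whose space is a positive solution together with all its infinite dimensional subspaces. These spaces descend from $GM$, and they owe their invariant subspaces to a scarcity of operators.

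Call an operator {\em transitive} if it has no non-trivial closed invariant subspace, and say that a space has the {\em invariant subspace property} (ISP) if it admits no transitive operator. Transitive operators were first constructed by P.~Enflo \cite{E} and C.J.~Read \cite{R1,R2}, and S.~Grivaux and M.~Roginskaya \cite{GR} extended Read's method to a large class of non-reflexive spaces. A transitive operator on Hilbert space was found very recently by Claude (Anthropic) \cite{C}; see also \cite{B,T}. That construction was adapted to $L_p$, $1<p<\infty$, in \cite{MG}.

It is natural to ask whether a positive solution has to resemble $GM$. We show that it does, if the ISP is required of all subspaces. An unconditional basis is {\em tight by support} \cite{FR} if no two disjointly supported infinite dimensional subspaces are isomorphic. The first such basis was built by Gowers \cite{G1}, as an unconditional version of $GM$. Our main result is

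\begin{thm}\label{main}
Every infinite dimensional real or complex Banach space has an infinite dimensional closed subspace $Y$ with one of the following properties.
\begin{itemize}
\item[a)] $Y$ is hereditarily indecomposable.
\item[b)] $Y$ has an unconditional basis which is tight by support.
\item[c)] $Y$ has an unconditional basis and admits a transitive quasinilpotent operator.
\end{itemize}
\end{thm}

Thus a space all of whose infinite dimensional subspaces have the ISP is saturated with spaces of types (a) and (b). These are the two classes with few operators in Gowers' classification \cite{G2}. By \cite{AM}, alternative (a) cannot be omitted.

A space of type (a) or (b) is not isomorphic to any of its proper subspaces; see \cite{GM} for (a), and Casazza's criterion in \cite{G1} for (b). So the invariant subspace problem is tied to Banach's hyperplane problem.

\begin{cor}
Every infinite dimensional Banach space has an infinite dimensional subspace which either admits a transitive operator or is not isomorphic to any of its proper subspaces. In particular, every minimal Banach space has an infinite dimensional subspace which admits a transitive operator.
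\end{cor}

Theorem \ref{main} rests on a criterion which produces a transitive operator on the whole space.

\begin{thm}\label{crit}
Let $X$ be a separable Banach space, and let $(e_i)_{i\in\N}$ be a normalized unconditional basis of a complemented subspace $Z$. Let $A$ be an operator on $Z$, with matrix $a_{ij}=e_i^*(Ae_j)$. Assume that there is $c>0$ such that, for infinitely many $n$, there are distinct indices $i_0,\dots,i_n$ with
$$|a_{i_0i_1}a_{i_1i_2}\cdots a_{i_{n-1}i_n}|\ge c^n.$$
Then $X$ admits a transitive quasinilpotent operator.
\end{thm}

The hypothesis holds if either the left or the right shift is bounded on $(e_i)$. It also holds if $(e_i)$ is equivalent, in some order, to a proper subset of itself. So Theorem \ref{crit} applies to $c_0$, to $\ell_p$ and $L_p$ for $1\le p<\infty$, and to Tsirelson's space and its dual. It applies to every infinite dimensional subspace of Schlumprecht's space $S$, because $S$ has a subsymmetric basis and is complementably minimal \cite{AS2}. We also obtain

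\begin{thm}\label{subseq}
If a Banach space with a normalized unconditional basis has the ISP, then every subsequence of the basis has a further subsequence of which no two disjoint subsequences are equivalent.
\end{thm}

We do not decide whether $GM$ itself has the ISP, since it contains no unconditional basic sequence. Nor do we decide whether alternative (b) is needed in Theorem \ref{main}.

Our proof does not use the results of \cite{C}, and it gives a new proof of the Hilbert space case. It does borrow ideas. As in \cite{C}, we pass to a limit of finite nilpotent matrices, and we connect a functional to a vector through a long nilpotent chain. Returning an orbit close to a given vector, with the help of a distant copy of an initial part of the space, is an idea of Read. The argument in \cite{C} depends on a dyadic martingale. We replace it by the convergence of a single series (Lemma \ref{sum}), and this is what frees the construction from the geometry of the space. The operator in Section \ref{sec3} is modelled on Kakutani's weighted shift, which is a limit of nilpotent operators and has positive spectral radius (see \cite{H}).

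Throughout, the scalars are real or complex, operators are bounded, and $x^*\otimes y$ denotes the operator $x\mapsto x^*(x)y$. For a polynomial $p$ we write $|p|$ for the sum of the moduli of its coefficients.

\section{Existence of transitive operators on spaces with a shift}\label{sec2}

In this section we prove Theorem \ref{crit}. We extend $A$ and the $e_i^*$ to $X$ by composing with a projection onto $Z$. Adjoining a Markushevich basis of the kernel of this projection, we obtain a countable biorthogonal system $(e_i,e_i^*)_{i\in\Gamma}$ with $\Gamma\supseteq\N$. Its vectors span a dense subspace and its functionals separate points. Fix $K\ge1$ such that
$$\Big\|\sum_{i\in\N}\theta_ie_i^*(x)e_i\Big\|\le K\|x\|\qquad(x\in X,\ |\theta_i|\le1).$$
A vector, functional or operator is called {\em finite} if it is a finite linear combination of the $e_i$, the $e_i^*$, or the $e_i^*\otimes e_j$, respectively. The indices which occur form its {\em support}.

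We begin with the condition that our operator will be built to satisfy. Given an operator $T$ and a functional $\f$, call $(\xi,\zeta)\in X\times X^*$ a {\em test pair} if
$$\|\xi\|,\|\zeta\|\le1,\qquad \f(\xi)\ne0,\qquad \zeta(T^j\xi)=0\ \text{ for all }j\ge1.$$

\begin{pro}\label{suff}
For $M\in\N$ let $(g_{M,t})_{t\in I_M}$ be a finite family in $X$, and put $\sigma_M(\zeta)=\sum_{t\in I_M}|\zeta(g_{M,t})|$. Assume that the functionals $T^{*j}\f$, $j\ge0$, separate points. Assume also that every test pair satisfies
\begin{equation}\label{c1}
\sum_{M=1}^\infty\sigma_M(\zeta)<\infty,
\end{equation}
and that for each $i\in\Gamma$ there is a constant $C_i$ such that, for infinitely many $N$,
\begin{equation}\label{c2}
|\zeta(e_i)|\le3\cdot2^{-N}+C_i\sum_{M\ge N}\sigma_M(\zeta).
\end{equation}
Then $T$ is transitive.
\end{pro}

\begin{proof}
A non-zero closed invariant subspace $Y$ contains a vector $\xi$ with $\|\xi\|\le1$ and $\f(\xi)\ne0$. If $\zeta\in Y^\perp$ and $\|\zeta\|\le1$, then $(\xi,\zeta)$ is a test pair. By \eqref{c1} and \eqref{c2}, $\zeta(e_i)=0$ for all $i$. Hence $Y=X$.
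\end{proof}

The construction needs two tools, whose proofs are given at the end of the section. After multiplying $A$ by $2/c$, we may assume that the products in Theorem \ref{crit} are unbounded. A {\em string} is a sequence $g_t=c_te_{i_t}$, $1\le t\le n$, with distinct $i_t\in\N$ and $c_t\ne0$, such that the functionals $g_t^*=c_t^{-1}e_{i_t}^*$ satisfy
$$g_t^*(Ag_{t+1})=1\qquad(1\le t<n).$$

\begin{lem}\label{string}
There is $\Lambda\ge1$ for which the following hold.
\begin{itemize}
\item[a)] For finitely many disjointly supported strings $(g_{m,t})_t$, any $l\ge1$ and any scalars $|\theta_{m,t}|\le1$,
$$\Big\|\sum_{m,t}\theta_{m,t}\,g^*_{m,t+l}\otimes g_{m,t}\Big\|\le\Lambda^l,$$
where the sum is over the terms which are defined. Consequently $\sum_{m,t}|g^*_{m,t+l}(\xi)\zeta(g_{m,t})|\le\Lambda^l\|\xi\|\|\zeta\|$.
\item[b)] Given a finite set $F\subset\Gamma$, $D\in\N$ and $\e>0$, there is a string $(g_t)_{t=1}^n$ supported outside $F$ with $n>D$, $\|g_1^*\|\le\e$ and $\sum_{t>n-D}\|g_t\|\le\e$.
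\end{itemize}
\end{lem}

\begin{lem}\label{link}
Let $S$ be a finite operator with $S^d=0$, $d\ge1$. Let $\psi\in X^*$ and $x\in X$ be finite, with $\psi(S^jx)=0$ for all $j\ge0$. Take $\tau>0$ and distinct members $f_1,\dots,f_L$ of $(e_i)_{i\in\N}$ outside the supports of $S$, $\psi$ and $x$, and put
$$S'=S+\tau\Big(\psi\otimes f_1+\sum_{i=1}^{L-1}f_i^*\otimes f_{i+1}+f_L^*\otimes x\Big).$$
Then $(S')^{L+2d}=0$, and the following hold.
\begin{itemize}
\item[a)] If $L=d$ and $\psi(\xi)\ne0$, then $x\in{\rm span}\{(S')^j\xi:j\ge1\}$.
\item[b)] Let $\delta>0$ and $\tau=L^{-2}$. If $L$ is large enough, then $\|S'-S\|\le\delta$, and $|\psi(\xi)\zeta(x)|\le\delta$ for all $\xi,\zeta$ of norm at most one which satisfy
\begin{equation}\label{null}
|\zeta((S')^j\xi)|\le2\cdot2^{-j^2}\qquad(j\ge1).
\end{equation}
\end{itemize}
\end{lem}

We call $S'-S$ a {\em link from $\psi$ to $x$}. In case (a) it is a {\em weak link}, and $\tau$ is at our disposal. In case (b) it is a {\em strong link of precision $\delta$}.

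We now fix the parameters. Put
$$\f=e_1^*,\qquad \rho_j=\tfrac12\,4^{-j}\Lambda^{-3\cdot2^{j-1}},\qquad\omega_0=1,\qquad\omega_j=\rho_1\cdots\rho_j,$$
and for two operators $S,S'$ put
$$\Delta(S,S')=\sup_{j\ge0}\ \omega_j^{-1}\,\|S^{*j}\f-(S')^{*j}\f\|.$$
Let $(\gamma_M)_{M\in\N}$ be a sequence in which every element of $\Gamma$ occurs infinitely often.

For $t\in\N$, let $2^{\nu(t)}$ be the largest power of $2$ dividing $t$. Let $\pi(t)$ be the least integer $t'>t$ with $\nu(t')=\nu(t)+1$. Then $\pi(t)-t$ equals $2^{\nu(t)}$ or $3\cdot2^{\nu(t)}$.

We construct finite nilpotent operators $T_0=0,T_1,T_2,\dots$. At any moment only finitely many indices have been used. The index $1$ counts as used from the start, and $\gamma_M$ counts as used from the beginning of stage $M$. A vector $e_i$ is {\em new} if $i\in\N$ has not been used. All strings, and the vectors $f_i$ of all links, are made of new vectors. Stage $M$ leads from $T_{M-1}$ to $T_M$ in four steps.

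\medskip
\noindent{\em Step 1: making $\f$ see the coordinate $\gamma_M$.}
Write $S=T_{M-1}$, and let $S^r=0$, $r\ge1$. Take new vectors $a_0,\dots,a_{r-1}$ and a small number $s$ with $0<s\le2^{-M}/K$. Put
$$U=s\sum_{j=1}^{r-1}a_j^*\otimes a_{j-1},\qquad\psi=e^*_{\gamma_M}+sa_0^*,\qquad x=e_1-\sum_{j=0}^{r-1}s^{-j-1}e^*_{\gamma_M}(S^je_1)\,a_j.$$
Then $(S+U)^r=0$, and $\psi((S+U)^jx)=0$ for all $j\ge0$. Let $S_M$ be $S+U$ plus a weak link from $\psi$ to $x$.

Since $\f(x)=1$, Lemma \ref{link}(a) shows that $\psi$ vanishes on the common kernel of the finitely many non-zero functionals $S_M^{*j}\f$. So $\psi$ is a linear combination of them. Thus there is a polynomial $q_M$ with
\begin{equation}\label{q}
\|e^*_{\gamma_M}-q_M(S_M)^*\f\|\le2^{-M}.
\end{equation}

\medskip
\noindent{\em Step 2: copying the orbit of $\f$.}
Let $E$ be the span of the vectors $e_i$ used so far, and choose $d=d_M\ge1$ with $S_M^d=0$. By Lemma \ref{string}(b) there is a new string $g_t=g_{M,t}$, $1\le t\le n=n_M$, with
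\begin{equation}\label{ends}
n>3\cdot2^d,\qquad\|g_1^*\|\le2^{-M},\qquad\sum_{t>n-3\cdot2^d}\|g_t\|\le2^{-M}.
\end{equation}
Let
$$I_M=\{t\in\N:\ \nu(t)<d,\ \ \pi^{\,d-1-\nu(t)}(t)\le n\},$$
where $\pi^k$ is the $k$-th iterate of $\pi$. If $t\in I_M$ and $\nu(t)<d-1$, then $\pi(t)\in I_M$. Every odd $t\le n-3\cdot2^{d-1}$ belongs to $I_M$; in particular $1\in I_M$. Define
$$V_M=\sum_{t\in I_M,\ \nu(t)<d-1}\rho_{\nu(t)+1}\,g^*_{\pi(t)}\otimes g_t,\qquad
J_Mx=\sum_{t\in I_M}\frac{\f(S_M^{\nu(t)}x)}{\omega_{\nu(t)}}\,g_t,$$
$$\psi_t=\psi_{M,t}=g_t^*+\omega_{\nu(t)}^{-1}S_M^{*\nu(t)}\f\qquad(t\in I_M).$$
Comparing the coefficients of $g_t$, and using $S_M^d=0$ when $\nu(t)=d-1$, we get
\begin{equation}\label{inter}
V_MJ_M=J_MS_M.
\end{equation}
The functionals $S_M^{*j}\f$ vanish on the string and on all new vectors. Therefore
\begin{equation}\label{kill}
\psi_t(g_u)=\delta_{tu}\qquad\text{and}\qquad\psi_t(z-J_Mz)=0\quad(z\in E).
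\end{equation}
We pass to the nilpotent operator $S_M+V_M$.

\medskip
\noindent{\em Step 3: strong links.}
For the pairs $t<u$ in $I_M$, one after another, we add a strong link of precision $\delta_M$ from $\psi_u$ to $g_t$.

To see that Lemma \ref{link} applies, let $G_t$ be the span of the $g_v$ with $v\le t$, together with the vectors $f_i$ of those links already added which end at some $g_v$ with $v\le t$. The operator $V_M$ and the links only lead from higher to lower indices. So $G_t$ is invariant under the current operator. Moreover $\psi_u$ vanishes on $G_t$ for $u>t$.

Finite sets $\mathcal P_1,\dots,\mathcal P_{M-1}$ of polynomials without constant term were chosen at the earlier stages. For such a polynomial $p$, the operator $p(V_M)$ is a linear combination of the $g_u^*\otimes g_t$ with $t<u$ in $I_M$. So we can take $\delta_M$ so small that, whenever $|\psi_u(\xi)\zeta(g_t)|\le\delta_M$ for all $t<u$ in $I_M$, we have
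\begin{equation}\label{prec}
\sum_{t<u}|\psi_u(\xi)\zeta(g_t)|\le2^{-M}\qquad\text{and}\qquad
\Big|\zeta\Big(p(V_M)\sum_{u\in I_M}\psi_u(\xi)g_u\Big)\Big|\le2^{-M}
\end{equation}
for all $p\in\mathcal P_1\cup\dots\cup\mathcal P_{M-1}$.

\medskip
\noindent{\em Step 4: the return.}
Put $x_M=e_{\gamma_M}-J_Me_{\gamma_M}$. By \eqref{inter} and \eqref{kill}, the current operator maps $z-J_Mz$ to $S_Mz-J_MS_Mz$ for every $z\in E$. So $\psi_1$ vanishes on the orbit of $x_M$. We add a weak link from $\psi_1$ to $x_M$, and call the result $T_M$. This link does not change the orbit of $x_M$. Hence
\begin{equation}\label{mom}
\f(T_M^jx_M)=\f(S_M^je_{\gamma_M})\qquad(j\ge0).
\end{equation}
Both $T_M$ and $\psi_1$ depend on finitely many coordinates. By Lemma \ref{link}(a) and compactness, there is a finite set $\mathcal P_M$ of polynomials without constant term such that
\begin{equation}\label{ret}
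\text{if }\|\xi\|\le1\text{ and }|\psi_{M,1}(\xi)|\ge2^{-M},\text{ then }\min_{p\in\mathcal P_M}\|p(T_M)\xi-x_M\|\le2^{-M}.
\end{equation}
This completes stage $M$, except that we have not yet said how small $U$ and the links must be. We first estimate the remaining terms $V_M$.

\begin{lem}\label{R}
For $M\ge0$ the series $R_M=\sum_{m>M}V_m$ converges strongly, and $\|R_M^k\|\le2^{-k^2}$ for all $k\ge1$.
\end{lem}

\begin{proof}
Consider a sum of finitely many of the $V_m$. Write it as $\sum_{j\ge1}W_j$, where $W_j$ collects the terms $\rho_j\,g^*_{m,\pi(t)}\otimes g_{m,t}$ with $\nu(t)=j-1$. By Lemma \ref{string}(a),
$$\|W_j\|\le\rho_j\big(\Lambda^{2^{j-1}}+\Lambda^{3\cdot2^{j-1}}\big)\le4^{-j}.$$
Also $W_iW_j=0$ unless $i=j-1$. So the $k$-th power of the sum has norm at most
$$\sum_{l\ge0}\ \prod_{j=l+1}^{l+k}4^{-j}=\frac{2^{-k^2-k}}{1-4^{-k}}\le2^{-k^2}.$$
On a finite vector the partial sums of $\sum V_m$ are eventually constant. The lemma follows.
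\end{proof}

Call the operators $U$ and the links {\em small terms}. Each small term can be chosen with arbitrarily small norm.

Adding $U$, $V_M$ or a strong link does not change the functionals $S^{*j}\f$ of the current operator $S$, because these functionals vanish on the range of the added term. Adding a weak link changes only a bounded number of them, and the change tends to $0$ with $\tau$.

So at any moment we may prescribe an $\e>0$ and require two things: the norms of all later small terms add up to at most $\e$, and so do the $\Delta$-distances between all later consecutive operators. We do this at the start with $\e=1$. Then $T_M$ converges strongly to
$$T=R_0+(\text{the sum of all small terms}),\qquad\|T\|\le2.$$
Moreover, every operator $S$ met in the construction satisfies
\begin{equation}\label{smooth}
\|S^{*j}\f\|\le(K+1)\,\omega_j\qquad(j\ge0).
\end{equation}

Suppose that $S$ is met in stage $M$, after Step 2. Then $SR_M=R_MS=0$ and $\|S+R_M\|\le2$, and $T-S-R_M$ is the sum of the later small terms. For a polynomial $p$ without constant term, the norm of $p(T)-p(S)-p(R_M)$ is therefore at most $\|T-S-R_M\|$ times a constant which depends only on $p$.

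Hence we can secure the following conditions. Each is obtained by prescribing an $\e$ which depends only on objects already constructed. If $S$ is the operator obtained just after a strong link of stage $M$, then
\begin{equation}\label{r1}
\|T^j-S^j-R_M^j\|\le2^{-j^2}\qquad\text{whenever }j\ge1\text{ and }S^j\ne0.
\end{equation}
For all $M$, all $p\in\mathcal P_M$ and all $m>M$,
\begin{equation}\label{r2}
\|p(T)-p(T_M)-p(R_M)\|\le2^{-M},\qquad|p|\,\Delta(T_M,S_m)\le1,
\end{equation}
\begin{equation}\label{r3}
\|q_M(T)^*\f-q_M(S_M)^*\f\|\le2^{-M}.
\end{equation}
For \eqref{r3} we use that $T^{*j}\f$ is the weak$^*$ limit of $T_m^{*j}\f$, so that bounds on $\Delta$ pass to $T$.

The construction is complete. It remains to check the conditions of Proposition \ref{suff}.

\begin{lem}\label{sum}
Every test pair satisfies \eqref{prec} for all $M$, and satisfies \eqref{c1}.
\end{lem}

\begin{proof}
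Let $S$ be the operator obtained just after a strong link of stage $M$. Since $\zeta(T^j\xi)=0$, Lemma \ref{R} and \eqref{r1} give $|\zeta(S^j\xi)|\le2\cdot2^{-j^2}$ for all $j\ge1$. By Lemma \ref{link}(b), $|\psi_{M,u}(\xi)\zeta(g_{M,t})|\le\delta_M$ for all $t<u$ in $I_M$. This gives \eqref{prec}.

Now let $t\in I_M$ with $t\le n_M-3\cdot2^{d_M}$, and let $u\in\{t+1,t+2\}$ be odd. Then $u\in I_M$ and $\psi_{M,u}=g^*_{M,u}+\f$. Hence
$$|\f(\xi)|\,|\zeta(g_{M,t})|\le|\psi_{M,u}(\xi)\zeta(g_{M,t})|+|g^*_{M,u}(\xi)\zeta(g_{M,t})|.$$
Sum over all these $t$ and over all $M$. By \eqref{prec} and Lemma \ref{string}(a), the right hand sides add up to at most $1+\Lambda+\Lambda^2$. By \eqref{ends}, the remaining $t\in I_M$ contribute at most $2^{-M}$ to $\sigma_M(\zeta)$. Since $\f(\xi)\ne0$, \eqref{c1} follows.
\end{proof}

\begin{lem}\label{back}
Every test pair satisfies \eqref{c2} for infinitely many $N$, with $C_i=(K+1)(\|e_i\|+1)+1$.
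\end{lem}

\begin{proof}
Take any $N$ with $\gamma_N=i$ and $2^{1-N}\le|\f(\xi)|$. By \eqref{ends}, $|\psi_{N,1}(\xi)|\ge2^{-N}$. By \eqref{ret} there is $p\in\mathcal P_N$ with $\|p(T_N)\xi-x_N\|\le2^{-N}$. Since $\zeta(p(T)\xi)=0$, the first inequality in \eqref{r2} gives
\begin{equation}\label{split}
\Big|\zeta(e_i)-\zeta(J_Ne_i)+\sum_{M>N}\zeta(p(V_M)\xi)\Big|\le2\cdot2^{-N}.
\end{equation}
By \eqref{smooth}, $|\zeta(J_Ne_i)|\le C_i\,\sigma_N(\zeta)$.

Let $M>N$. We have
$$\sum_{u\in I_M}\psi_{M,u}(\xi)g_{M,u}=\sum_{u\in I_M}g^*_{M,u}(\xi)g_{M,u}+J_M\xi.$$
Apply $p(V_M)$ and use \eqref{inter}. This yields
$$p(V_M)\xi=p(V_M)\sum_{u\in I_M}\psi_{M,u}(\xi)g_{M,u}-J_M\,p(S_M)\xi.$$
By \eqref{prec}, $\zeta$ has modulus at most $2^{-M}$ on the first term.

To estimate the second term we bound its coefficients. Recall that $(\omega_j)$ is decreasing. The second inequality in \eqref{r2}, followed by \eqref{smooth} and \eqref{mom}, gives
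\begin{align*}
|\f(S_M^j\,p(S_M)\xi)|&\le|\f(T_N^j\,p(T_N)\xi)|+\omega_j\\
&\le|\f(T_N^jx_N)|+(K+1)\omega_j+\omega_j\\
&=|\f(S_N^je_i)|+(K+2)\omega_j\ \le\ C_i\,\omega_j.
\end{align*}
So $J_M\,p(S_M)\xi$ is a combination of the $g_{M,t}$ with coefficients of modulus at most $C_i$. This bound does not depend on the size of $p$. Therefore
$$|\zeta(p(V_M)\xi)|\le2^{-M}+C_i\,\sigma_M(\zeta).$$
Inserting these estimates in \eqref{split} gives \eqref{c2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
By \eqref{q} and \eqref{r3}, every $e_i^*$ lies in the closed span of the functionals $T^{*j}\f$. So these functionals separate points. By Lemmas \ref{sum} and \ref{back} and Proposition \ref{suff}, $T$ is transitive.

By Lemma \ref{R}, $T$ is a compact perturbation of the quasinilpotent operator $R_0$. So any non-zero point of the spectrum of $T$, or of its complexification in the real case, is an eigenvalue. It would yield an invariant subspace of dimension one or two. Hence $T$ is quasinilpotent.
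\end{proof}

We now supply the two postponed proofs.

\begin{proof}[Proof of Lemma \ref{string}]
Put $\Lambda=\max(1,K^2\|A\|)$.

(a) We use the usual averaging argument for the diagonal of a matrix (see \cite[1.c.8]{LT}). For independent random signs $\e_{m,t}$ put
$$D_1=\sum\e_{m,t}\theta_{m,t}\,g^*_{m,t}\otimes g_{m,t},\qquad D_2=\sum\e_{m,t}\,g^*_{m,t+1}\otimes g_{m,t+1},$$
where both sums omit the last index $t$ of each string. Both operators have norm at most $K$. The expectation of $D_1AD_2$ is $\sum\theta_{m,t}\,g^*_{m,t+1}\otimes g_{m,t}$. This proves the case $l=1$. For general $l$, the operator is a product of $l$ operators of this kind. The last assertion follows by choosing the $\theta_{m,t}$ suitably.

(b) The entries $a_{ij}$ have modulus at most $\Lambda$. Deleting the elements of $F$ from a path $i_0,\dots,i_n$ removes at most $2\#F$ factors from the product and leaves at most $\#F+1$ paths. So the products $P=a_{i_1i_2}\cdots a_{i_{n-1}i_n}$ over paths of distinct indices outside $F$ are still unbounded. If $|P|$ is large, then so is $n$.

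Given such a path, choose $c_n\ne0$ and put $c_t=a_{i_ti_{t+1}}c_{t+1}$. This defines a string with
$$\|g_t\|\le\Lambda^{n-t}\|g_n\|\qquad\text{and}\qquad\|g_1^*\|\,\|g_n\|\le K/|P|.$$
Take $c_n=\e/(D\Lambda^D)$, and take $|P|$ large enough.
\end{proof}

\begin{proof}[Proof of Lemma \ref{link}]
Put $h_k=f_k$ for $1\le k\le L$, and $h_k=\tau^{L+1-k}S^{k-L-1}x$ for $k>L$. Since $\psi$ vanishes on the orbit of $x$, we have $S'h_k=\tau h_{k+1}$ for all $k\ge1$. Given $\xi\in X$, put
$$\alpha_i=\tau^i\psi(S^{-i}\xi)\ \ (i\le0),\qquad\alpha_i=f_i^*(\xi)\ \ (1\le i\le L),\qquad\alpha_i=0\ \ (i>L).$$
Induction on $j\ge1$ gives
$$(S')^j\xi=S^j\xi+\tau^j\sum_{k\ge1}\alpha_{k-j}h_k.$$
We have $\alpha_i=0$ for $i\le-d$, and $h_k=0$ for $k>L+d$. So $(S')^{L+2d}=0$.

Given also $\zeta\in X^*$, form the polynomials
$$P(z)=\sum_i\alpha_iz^{i+d},\qquad Q(z)=\sum_{k\ge1}\zeta(h_k)z^{L+d+1-k}.$$
The coefficients of $z^d$ in $P$ and $Q$ are $\psi(\xi)$ and $\zeta(x)$, respectively. For $0\le m\le L+d+1$, the coefficient of $z^m$ in $PQ$ is
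\begin{equation}\label{coef}
b_m=\tau^{-j}\zeta((S')^j\xi),\qquad\text{where }j=L+2d+1-m\ge d.
\end{equation}

(a) Suppose that $\zeta$ vanishes on $(S')^j\xi$ for all $j\ge1$. By \eqref{coef}, $PQ$ is divisible by $z^{2d+1}$. Since $\psi(\xi)\ne0$, the polynomial $P$ is not divisible by $z^{d+1}$. So $Q$ is divisible by $z^{d+1}$, and $\zeta(x)=0$. The span in (a) is finite dimensional, so the Hahn--Banach theorem shows that it contains $x$.

(b) We have $\|S'-S\|\le L^{-2}(\|\psi\|+KL+K\|x\|)$, which tends to $0$.

Let $\xi,\zeta$ have norm at most one and satisfy \eqref{null}. The coefficients of $P$ and $Q$ have modulus at most $B=CL^{2d}$, where $C\ge1$ depends only on $S$, $\psi$, $x$ and $K$. If $m\le L/2$, then $j\ge L/2$ in \eqref{coef}. So for large $L$,
$$|b_m|\le2\,(L^22^{-j})^j\le2\cdot2^{-L}.$$
For all $m$ we have $|b_m|\le(m+1)B^2$. Hence $|PQ|\le2^{-L/3}$ on the circle $|z|=1/2$, provided $L$ is large.

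One of the two polynomials, call it $H$, therefore satisfies $|H|\le2^{-L/6}$ on a subset of this circle of normalized measure at least $1/2$. Also $|H|\le2B$ on the whole circle. The Poisson kernel of the disc $|z|<1/2$ is at least $1/3$ at points with $|z|\le1/4$. The subharmonicity of $\log|H|$ now gives
$$|H(z)|\le2B\cdot2^{-L/36}\qquad(|z|\le1/4).$$
Cauchy's estimate for the coefficient of $z^d$ yields
$$\min(|\psi(\xi)|,|\zeta(x)|)\le4^d\cdot2CL^{2d}\,2^{-L/36}.$$
The right hand side tends to $0$ as $L\to\infty$. Since $|\psi(\xi)|\le\|\psi\|$ and $|\zeta(x)|\le\|x\|$, this proves (b).
\end{proof}

\section{The construction of shifts on subspaces}\label{sec3}

We now deduce Theorems \ref{main} and \ref{subseq} from Theorem \ref{crit}.

Let $(y_i)$ be a normalized $1$-unconditional basic sequence. All block sequences below are normalized. A {\em $C$-pair} in $(y_i)$, where $C\ge1$, consists of two block sequences $(u_i)$ and $(v_i)$ with the following properties. Every $u_i$ is disjoint from every $v_j$, and $u_i\mapsto v_i$ extends to an isomorphism $\alpha$ with $\|\alpha\|,\|\alpha^{-1}\|\le C$. A {\em pair} is a $C$-pair for some $C$.

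\begin{pro}\label{odo}
Assume that there is a pair in every block sequence of $(y_i)$. Then there is a normalized, disjointly supported sequence whose closed span $Z$ admits an operator $A$ as in Theorem \ref{crit}.

If instead every subsequence of $(y_i)$ contains a pair consisting of two subsequences, then such a sequence can be chosen among the $y_i$.
\end{pro}

\begin{proof}
We first find a constant $C$ and a block sequence, all of whose block sequences contain a $C$-pair. If this were impossible, there would be sequences $(y_i^k)_i$, $k\in\N$, each a block sequence of the preceding one, such that the $k$-th contains no $k$-pair. The diagonal sequence $(y_k^k)$ contains a $C$-pair for some $C$. Take $k\ge C$ and discard finitely many terms of this pair. We get a $k$-pair in $(y_i^k)_i$, a contradiction.

Let $Y_0$ be the closed span of the block sequence just found. Recursively, choose a $C$-pair $(u_i^k),(v_i^k)$ in the basis of $Y_{k-1}$. Let $Y_k$ be the closed span of $(u_i^k)_i$, and define
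$$\alpha_k:Y_k\to Y_{k-1},\qquad\alpha_ku_i^k=v_i^k.$$
The map $\alpha_k$ preserves disjointness, and $\alpha_k(Y_k)$ is disjoint from $Y_k$. Let $\alpha_k^1=\alpha_k$, and let $\alpha_k^0$ be the inclusion of $Y_k$ in $Y_{k-1}$.

For $M\in\N$ and $t=\sum_{k=1}^Mt_k2^{k-1}$, with $t_k\in\{0,1\}$, put
$$z_{M,t}=\alpha_1^{t_1}\alpha_2^{t_2}\cdots\alpha_M^{t_M}u^M_{i(M)}.$$
For fixed $M$ these $2^M$ vectors are pairwise disjoint. Indeed, let $k$ be the first digit in which two values of $t$ differ. Before the common first $k-1$ maps are applied, one vector lies in $Y_k$ and the other in $\alpha_k(Y_k)$.

For fixed $M$ and $t$, the vectors obtained from different values of $i(M)$ are also disjoint, and they are finitely supported. So we can choose $i(1),i(2),\dots$ in such a way that all the $z_{M,t}$ are pairwise disjoint. After normalization they form a $1$-unconditional basis of their closed span $Z$.

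For $j\ge0$, let $P_j$ be the coordinate projection of $Z$ onto the closed span of those $z_{M,t}$ for which $t\ge1$ and $\nu(t)=j$. The binary digits of such a $t$ begin with $j$ zeros and a one. The digits of $t-1$ begin with $j$ ones and a zero, and the remaining digits agree. Hence the range of $P_j$ lies in $\alpha_{j+1}(Y_{j+1})$, and the operator
$$A_j=\alpha_1\cdots\alpha_j\,\alpha_{j+1}^{-1}P_j$$
maps each of these $z_{M,t}$ to $z_{M,t-1}$. So $A_j$ is an operator on $Z$ with $\|A_j\|\le C^{j+1}$. Therefore
$$A=\sum_{j\ge0}(2C)^{-j-1}A_j$$
is an operator on $Z$, and $Az_{M,t}=(2C)^{-\nu(t)-1}z_{M,t-1}$ for $t\ge1$.

Put $n=2^M-1$. Exactly $2^{M-1-j}$ of the numbers $t=1,\dots,n$ have $\nu(t)=j$. Hence
$$\sum_{t=1}^n(\nu(t)+1)\le2^{M+1}\le4n.$$
In the normalized basis, the product of the entries of $A$ along the path $z_{M,0},\dots,z_{M,n}$ is
$$\frac{\|z_{M,0}\|}{\|z_{M,n}\|}\prod_{t=1}^n(2C)^{-\nu(t)-1}\ \ge\ C^{-M}(2C)^{-4n}\ \ge\ (2C)^{-5n}.$$
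So $A$ satisfies the hypothesis of Theorem \ref{crit}, with $c=(2C)^{-5}$.

For the second assertion, repeat the argument with subsequences in place of block sequences. Each $\alpha_k$ then maps members of $(y_i)$ to members of $(y_i)$, so every $z_{M,t}$ is one of the $y_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Gowers' dichotomy \cite{G2}, every infinite dimensional Banach space contains an HI subspace or an unconditional basic sequence. So we may assume, after renorming, that the space has a normalized $1$-unconditional basis.

If every block sequence contains a pair, then Proposition \ref{odo} and Theorem \ref{crit}, applied with $X=Z$, give a subspace of type (c).

Otherwise some block sequence contains no pair. We claim that it is tight by support. Suppose that $W:F\to G$ is an isomorphism between two disjointly supported infinite dimensional subspaces of its closed span. For every $n$ there is a unit vector $x\in F$ such that the first $n$ coordinates of both $x$ and $Wx$ vanish. A gliding hump argument and the principle of small perturbations then give two equivalent seminormalized block sequences, supported in the supports of $F$ and $G$ respectively. By unconditionality their normalizations form a pair, a contradiction. So this block sequence spans a subspace of type (b).
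\end{proof}

\begin{proof}[Proof of Theorem \ref{subseq}]
We may assume that the basis is $1$-unconditional. If the conclusion fails, then some subsequence satisfies the second hypothesis of Proposition \ref{odo}. The space $Z$ given by that proposition is spanned by a subset of the basis, so it is complemented. By Theorem \ref{crit}, the whole space admits a transitive operator.
\end{proof}

{\footnotesize
\begin{thebibliography}{AS2}

\bibitem[AS]{AS} G.~Androulakis and Th.~Schlumprecht, {\em Strictly singular, non-compact operators exist on the space of Gowers and Maurey}, J. London Math. Soc. (2) 64 (2001), 655--674.

\bibitem[AS2]{AS2} G.~Androulakis and Th.~Schlumprecht, {\em The Banach space $S$ is complementably minimal and subsequentially prime}, Studia Math. 156 (2003), 227--242.

\bibitem[AH]{AH} S.A.~Argyros and R.G.~Haydon, {\em A hereditarily indecomposable $\mathcal L_\infty$-space that solves the scalar-plus-compact problem}, Acta Math. 206 (2011), 1--54.

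\bibitem[AM]{AM} S.A.~Argyros and P.~Motakis, {\em A reflexive hereditarily indecomposable space with the hereditary invariant subspace property}, Proc. London Math. Soc. 108 (2014), 1381--1416.

\bibitem[ArS]{ArS} N.~Aronszajn and K.T.~Smith, {\em Invariant subspaces of completely continuous operators}, Ann. of Math. 60 (1954), 345--350.

\bibitem[B]{B} C.~Badea, {\em Quasinilpotent and quasidiagonal operators without invariant subspaces on real and complex Hilbert spaces}, arXiv:2612.11974.

\bibitem[C]{C} Claude (Anthropic), preprint on the invariant subspace problem for Hilbert space, Hexagon 2612.00240 (2026).

\bibitem[E]{E} P.~Enflo, {\em On the invariant subspace problem for Banach spaces}, Acta Math. 158 (1987), 213--313.

\bibitem[FR]{FR} V.~Ferenczi and C.~Rosendal, {\em Banach spaces without minimal subspaces}, J. Funct. Anal. 257 (2009), 149--193.

\bibitem[G1]{G1} W.T.~Gowers, {\em A solution to Banach's hyperplane problem}, Bull. London Math. Soc. 26 (1994), 523--530.

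\bibitem[G2]{G2} W.T.~Gowers, {\em An infinite Ramsey theorem and some Banach-space dichotomies}, Ann. of Math. 156 (2002), 797--833.

\bibitem[GM]{GM} W.T.~Gowers and B.~Maurey, {\em The unconditional basic sequence problem}, J. Amer. Math. Soc. 6 (1993), 851--874.

\bibitem[GR]{GR} S.~Grivaux and M.~Roginskaya, {\em A general approach to Read's type constructions of operators without non-trivial invariant closed subspaces}, arXiv:1301.6143.

\bibitem[H]{H} P.R.~Halmos, {\em A Hilbert space problem book}, 2nd ed., Springer, 1982.

\bibitem[LT]{LT} J.~Lindenstrauss and L.~Tzafriri, {\em Classical Banach spaces I}, Springer, 1977.

\bibitem[MG]{MG} D.~Mathur and D.~Gupta, {\em Quasinilpotent counterexamples to the invariant subspace problem on reflexive $L^p$ spaces}, arXiv:2612.12033.

\bibitem[R1]{R1} C.J.~Read, {\em A solution to the invariant subspace problem on the space $\ell_1$}, Bull. London Math. Soc. 17 (1985), 305--317.

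\bibitem[R2]{R2} C.J.~Read, {\em Quasinilpotent operators and the invariant subspace problem}, J. London Math. Soc. (2) 56 (1997), 595--606.

\bibitem[T]{T} T.~Tao, {\em A motivated explanation of the negative solution to the invariant subspace problem}, arXiv:2612.21477.

\end{thebibliography}
}

\end{document}
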